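\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\dd}{\,\mathrm d}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{mydef}[lem]{Definition}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{assumptions}{Standing Assumptions}
\numberwithin{equation}{section}

\title{SRB measures for injective piecewise affine planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Piecewise affine planar maps, such as the Lozi maps, are known to have SRB measures when they are uniformly hyperbolic and their singularities satisfy further conditions. For $C^\infty$ surface diffeomorphisms, by Burguet's solution of a conjecture of Viana, a positive Lyapunov exponent on a set of positive area is enough.

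We prove that it is also enough for every injective piecewise affine planar map, continuous or not. Almost every point with a positive upper exponent lies in the basin of an ergodic hyperbolic SRB measure, and only finitely many such measures have an exponent above a given positive number. The result fails without injectivity, and it fails in dimension three.
\end{abstract}
\maketitle

\section{Introduction}
A basic question about a chaotic system is whether instability of orbits, observed on a set of positive volume, forces those orbits to have well defined statistics. Viana \cite{Vi} conjectured that a smooth map whose Lyapunov exponents are non-zero Lebesgue almost everywhere has a Sinai--Ruelle--Bowen (SRB) measure. Results of this kind were obtained for unimodal maps in \cite{Ke} and for non-uniformly expanding maps in \cite{ABV}. For $C^\infty$ surface diffeomorphisms, Burguet \cite{Bur} showed that almost every point with a positive upper exponent is in the basin of an SRB measure; see \cite{BCS1} for another proof of existence. Singularities add a new obstacle: sets can be cut faster than they are stretched, and then even uniform expansion does not suffice \cite{Ts}.

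Consider then a piecewise smooth map $T$ of a surface. Its \emph{complexity} is the largest number of smoothness domains of $T^n$ which meet at a point. The theory of SRB measures for such maps \cite{CL,Y1,Pes,Sat,Y2,DL,BG} starts from uniform hyperbolicity. It adds conditions on the singularities, typically transversality to the unstable cones and a bound on the complexity. Their role is to give an estimate such as
\begin{equation}\label{e_exp}
\sum_i\Lambda_i^{-1}<1,
\end{equation}
where the sum runs over the pieces into which an iterate of $T$ cuts a short unstable curve, and $\Lambda_i$ is the least expansion on the $i$-th piece. Without invariant cones, Viana's question has to our knowledge remained open even for the Lozi family, which has just two affine branches.

For dispersing billiards with corner points, De Simoi and T\'oth \cite{DT} proved \eqref{e_exp} by counting only some of the pieces. The nearly grazing ones are paid for by their expansion. The others are counted by following the \emph{active} sectors around a singular point, those which can still be cut, and showing that their number does not grow. We adapt both parts of this scheme. Around a singular point we count only the sectors which are cut twice within a short time. Injectivity leaves room for boundedly many of them in each generation, and the remaining sectors are cut too rarely to matter. We then replace \eqref{e_exp} by an estimate along individual orbits. The cuts of short segments are charged to the complexity, so they absorb only a small part of the expansion. The rest of the expansion has to show up as cuts of long segments.

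In this paper we use these estimates to answer Viana's question, in the strong form of \cite{Bur}, for all injective piecewise affine planar maps. We make no assumption on cones, transversality, complexity or recurrence to the singularities. We also show that the measures obtained are mixing up to a period, and that finitely many of them have an exponent above any given positive threshold. The smooth counterpart of this finiteness comes from \cite{BCS2}.

The closest earlier works are \cite{Bur} and Buzzi's study of measures of maximal entropy for piecewise affine surface homeomorphisms \cite{Buz}. Our good times are modelled on the hyperbolic times of \cite{ABV} and the geometric times of \cite{Bur}. The use of entropy to rule out degenerate stable sets is in the spirit of \cite{Buz}, and the last step of the proof of Lemma~\ref{l_stable} is Hopf's argument. Subexponential complexity is known for piecewise affine surface homeomorphisms \cite{Buz}, and under additional conditions for piecewise hyperbolic maps \cite{Per}. We prove it for all injective piecewise analytic planar maps. Our Main Theorem, however, does need affine branches, and we make no claim about nonlinear ones.

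\section{Definitions}
In this section we fix the setting, state four technical lemmata and deduce the Main Theorem from them. From ergodic theory we use only the theorems of Birkhoff and Oseledets, the ergodic decomposition, and basic facts on entropy and on the Pinsker algebra.

Let $\A$ be a finite alphabet. For each $a\in\A$, let $X_a\subset\R^2$ be a bounded open set and let $T_a$ be a diffeomorphism defined on a neighborhood of $\overline{X_a}$. Put $X=\bigcup_aX_a$, and define $T:X\to\R^2$ by $T=T_a$ on $X_a$.

\begin{assumptions}\
\begin{itemize}
\item[(A0)] The sets $X_a$ are pairwise disjoint, and so are the sets $Y_a=T_aX_a$.
\item[(A1)] Each $X_a$ is a convex polygon and each $T_a$ is affine.
\end{itemize}
\end{assumptions}

Convexity is no restriction, since polygons can be subdivided. Maps of the torus are covered by cutting it open. Orbits are allowed to escape, and we write $X^+$ for the set of points whose forward orbit stays in $X$. If $TX\subset\overline X$, then $X^+$ has full area in $X$.

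Fix a closed disc $D\supset X\cup TX$, of diameter $R$, and a number $\Lambda\geq1$ bounding all the norms $\|DT_a^{\pm1}\|$. We denote length by $|\cdot|$, and normalized length on a segment $W$ by $m_W$. For a word $w=a_0\cdots a_{n-1}$ put
\[
T_w=T_{a_{n-1}}\circ\cdots\circ T_{a_0},\qquad Z_w=\{x: T^kx\in X_{a_k}\text{ for }0\leq k<n\},\qquad Y_w=T_wZ_w .
\]
These sets are open convex polygons, possibly empty. For fixed $n$ the $Z_w$ are pairwise disjoint, and by (A0) so are the $Y_w$. Let $K_n\geq1$ be the least integer such that, among words of length $n$, no point lies in more than $K_n$ of the sets $\overline{Z_w}$ or in more than $K_n$ of the sets $\overline{Y_w}$.

\begin{lem}[Complexity]\label{l_complexity}
We have $\frac1n\log K_n\to0$. This remains true if (A1) is replaced by the assumption that the $X_a$ are semianalytic and the $T_a$ are real analytic.
\end{lem}

For $x\in X^+$ and a vector $v\neq0$ define
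\[
\lambda(x)=\limsup_{n\to\infty}\frac1n\log\|DT^n(x)\|,\qquad \lambda(x,v)=\limsup_{n\to\infty}\frac1n\log|DT^n(x)v| .
\]
Let $\nu$ be an ergodic invariant probability measure on $X$, with Lyapunov exponents $\lambda^-\leq\lambda^+$. Almost every $x$ has a two-sided itinerary $(a_n)_{n\in\Z}$. The points with the same past as $x$ form the convex set $U(x)=\bigcap_{n\geq1}Y_{a_{-n}\cdots a_{-1}}$, whose backward images are bounded. So if $\lambda^-<0<\lambda^+$, then $U(x)$ is a point or a segment in the unstable Oseledets direction: it is the local unstable manifold of $x$.

\begin{mydef}
The ergodic measure $\nu$ is an \emph{SRB measure} if $\lambda^-<0<\lambda^+$ and its conditional measures on the sets $U(x)$ are absolutely continuous with respect to length. Its \emph{basin} $B(\nu)$ is the set of $x\in X^+$ such that
\[
\frac1n\sum_{k<n}\delta_{T^kx}\to\nu\ \text{ weakly}\qquad\text{and}\qquad\frac1n\log\|DT^n(x)\|\to\lambda^+ .
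\]
We call $\nu$ \emph{mixing up to a period} if $X$ splits mod $0$ into $p$ cyclically permuted sets, on each of which $T^p$ has the K-property.
\end{mydef}

Basins of distinct measures are disjoint. Moreover $\nu(B(\nu))=1$ and $T^{-1}B(\nu)\subset B(\nu)$.

Let $\gamma\subset D$ be a segment. If $x\in\gamma\cap Z_w$ and $w$ has length $n$, put $J_n(x)=\gamma\cap Z_w$ and $\gamma_n(x)=T^nJ_n(x)$. Given constants $\delta,C,c>0$, we call $n$ a \emph{good time} for $x$ if
\[
|\gamma_n(x)|\geq\delta\qquad\text{and}\qquad |T^kJ_n(x)|\leq Ce^{-c(n-k)}\quad\text{for }0\leq k\leq n .
\]
This property depends only on the interval $J_n(x)$.

\begin{lem}[Growth]\label{l_growth}
For every $\chi>0$ there are $\delta,C,c,\beta>0$ with the following property. Let $\gamma\subset D$ be any segment, with direction $v$. Then for $m_\gamma$-almost every $x\in X^+$ with $\lambda(x,v)>\chi$, the good times have upper density at least $\beta$.
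\end{lem}

Limits of orbits may lie on the singularities, so we record their itineraries as well. Let $\Omega$ be the set of sequences $y=(a_n,x_n)_{n\in\Z}$ in $\A\times D$ such that
\[
x_{n+1}=T_{a_n}x_n\qquad\text{and}\qquad x_m\in\overline{Z_{a_m\cdots a_n}}\qquad\text{for all }m\leq n .
\]
It is compact and invariant under the shift $\sigma$. We write $a^-=(a_n)_{n<0}$ and $a^+=(a_n)_{n\geq0}$, and let $\A^-$ be the compact space of all pasts.

Fix $\chi$ and the constants of Lemma~\ref{l_growth}. Let $\Gamma$ be the set of pairs $(a^-,W)$, with $a^-\in\A^-$ and $W\subset D$ a closed segment, such that
\[
|W|\geq\delta\qquad\text{and}\qquad|T_{a_{-n}\cdots a_{-1}}^{-1}W|\leq Ce^{-cn}\quad\text{for all }n\geq1 .
\]
With the Hausdorff distance on segments, $\Gamma$ is compact.

\begin{mydef}
A \emph{marked measure} is a pair $(\mu,\kappa)$, where $\mu$ is a $\sigma$-invariant probability measure on $\Omega$ and $\kappa$ is a non-zero measure on $\Gamma$, such that
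\begin{equation}\label{e_marked}
\int_\Gamma\int_Wf(a^-,x)\dd m_W(x)\dd\kappa(a^-,W)\leq\int_\Omega f(a^-,x_0)\dd\mu
\end{equation}
for every continuous, hence every Borel, function $f\geq0$ on $\A^-\times D$.
\end{mydef}

The marked measures with $\kappa(\Gamma)\geq\beta$ form a weakly compact set.

\begin{lem}[Limits of orbits]\label{l_limit}
Let $\gamma\subset D$ be a segment. For $m_\gamma$-almost every $x\in X^+$ whose good times have upper density at least $\beta$, there is a marked measure $(\mu,\kappa)$ with $\kappa(\Gamma)\geq\beta$ such that:
\begin{enumerate}[(i)]
\item the law of $x_0$ under $\mu$ is an accumulation point of $\frac1n\sum_{k<n}\delta_{T^kx}$;
\item if $(a^-,W)\in\operatorname{supp}\kappa$, then $\overline{\gamma_n(x)}\to W$ along a sequence of good times $n\to\infty$.
\end{enumerate}
\end{lem}

\begin{lem}[Stable segments]\label{l_stable}
Let $(\mu,\kappa)$ be a marked measure. There exist a pair $(a^-,W)\in\operatorname{supp}\kappa$, a number $\eta>0$ and an SRB measure $\nu$, mixing up to a period, such that $|W'\cap B(\nu)|\geq\eta$ for every segment $W'$ at distance less than $\eta$ from $W$.
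\end{lem}

The four lemmata are proved in the next section. They combine to give the following result.

\begin{mthm}
Let $T$ satisfy the Standing Assumptions (A0--A1). Then:
\begin{enumerate}[(a)]
\item Lebesgue almost every $x\in X^+$ with $\lambda(x)>0$ lies in the basin of an SRB measure;
\item for every $\chi>0$, only finitely many SRB measures have $\lambda^+>\chi$;
\item every SRB measure has a basin of positive area and is mixing up to a period.
\end{enumerate}
\end{mthm}

\begin{proof}
We begin with (b) and (c). Fix $\chi>0$, and let $(\nu_i)$ be a sequence of SRB measures with $\lambda^+>\chi$. By absolute continuity, some unstable segment of $\nu_i$, with direction $v$, contains a set of positive length of points $x\in B(\nu_i)$ with $\lambda(x,v)>\chi$. Lemmata~\ref{l_growth} and~\ref{l_limit} give a marked measure $(\mu_i,\kappa_i)$ with $\kappa_i(\Gamma)\geq\beta$, for which $x_0$ has law $\nu_i$. By \eqref{e_marked},
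\begin{equation}\label{e_full}
m_{W'}(B(\nu_i))=1\qquad\text{for $\kappa_i$-almost every segment }W'.
\end{equation}

Pass to a subsequence converging to a marked measure $(\mu,\kappa)$, and take $W,\eta,\nu$ from Lemma~\ref{l_stable}. The pairs whose segment is at distance less than $\eta$ from $W$ form an open set of positive $\kappa$-measure. This set has positive $\kappa_i$-measure for large $i$. By \eqref{e_full}, $B(\nu_i)$ then meets $B(\nu)$, so $\nu_i=\nu$. Hence the $\nu_i$ cannot all be distinct, which proves (b).

Taking a constant sequence shows that every SRB measure satisfies the conclusion of Lemma~\ref{l_stable}. Fubini's theorem, applied to parallel translates of $W$, gives (c).

By (b) there are at most countably many SRB measures, so the union $B$ of their basins is a Borel set. Suppose that (a) fails. For some $\chi>0$ and some coordinate vector $v$, the set
\[
G=\{x\in X^+\setminus B:\lambda(x,v)>\chi\}
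\]
then has positive area. Choose a segment $\gamma$ with direction $v$ and $|G\cap\gamma|>0$. Choose a density point $x\in G\cap\gamma$ to which Lemmata~\ref{l_growth} and~\ref{l_limit} apply, and take $W,\eta,\nu$ from Lemma~\ref{l_stable} for the resulting marked measure.

At good times $|J_n(x)|\leq Ce^{-cn}$, so along these times the proportion of $J_n(x)$ occupied by $G$ tends to $1$. On the other hand, by Lemma~\ref{l_limit}(ii), there are infinitely many good times at which $B(\nu)$ occupies a proportion at least $\eta/R$ of $\gamma_n(x)$. Since $T^n$ is affine on $J_n(x)$ and $T^{-n}B(\nu)\subset B(\nu)$, it occupies at least the same proportion of $J_n(x)$. This contradicts $G\cap B=\emptyset$.
\end{proof}

\begin{cor}
Let $T$ satisfy (A0--A1).
\begin{enumerate}[(i)]
\item $T$ has an SRB measure if and only if $\{\lambda>0\}$ has positive area.
\item If $\lambda$ is bounded away from zero and positive almost everywhere on $X^+$, for instance if $T$ preserves an expanded cone field, then there are finitely many SRB measures, and their basins cover almost all of $X^+$.
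\item If $T$ preserves area on $X$, then $\{\lambda>0\}$ is, mod $0$, a union of ergodic components of positive area. For each $\chi>0$, finitely many of them have exponent larger than $\chi$.
\end{enumerate}
\end{cor}
\begin{proof}
Items (i) and (ii) are immediate, because $\lambda=\lambda^+$ on each basin. In (iii), the area restricted to $B(\nu)$ is an invariant measure for which almost every orbit is distributed according to $\nu$. It is therefore a multiple of $\nu$.
\end{proof}

\begin{cor}
Consider the Lozi map $(s,t)\mapsto(1-a|s|+t,\,bs)$, with any $a\in\R$ and $b\neq0$. Almost every point with a bounded forward orbit and a positive upper exponent lies in the basin of an SRB measure.
\end{cor}
\begin{proof}
Apply the Main Theorem to the two halves of the square $(-M,M)^2$ cut along $s=0$, for $M=1,2,\dots$
\end{proof}

\begin{rmk}
Neither injectivity nor the dimension can be dropped, as cone examples of the type used in \cite{KR} show. On the triangles $X_j=\{0<s<1,\ js<2t<(j+1)s\}$, $j=0,1$, put
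\[
T(s,t)=\tfrac23(s,\,2t-js).
\]
Vertical vectors are expanded by $4/3$, but all orbits tend to the origin, so there is no SRB measure. Now add a coordinate $u\in(0,s)$, mapped to $(u+js)/3$. The resulting map is injective and has exponents $\log\frac43$, $\log\frac23$ and $\log\frac13$. Its orbits still tend to the origin.
\end{rmk}

\begin{rmk}
The analytic case of Lemma~\ref{l_complexity} has a separate use. For an injective, uniformly hyperbolic planar map with analytic branches and semianalytic pieces, it shows that $K_N$ is smaller than the least unstable expansion of $T^N$ once $N$ is large. Inequalities of this kind are assumed in \cite{Y2,DL,BG}.
\end{rmk}

\section{Proof of main technical lemmata}
We first prove Lemmata~\ref{l_growth}, \ref{l_limit} and~\ref{l_stable}, assuming Lemma~\ref{l_complexity}. The count of sectors which proves the latter comes last.

\begin{proof}[Proof of Lemma~\ref{l_growth}]
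By Lemma~\ref{l_complexity} we can fix $N$ with $2\log(4K_N)\leq\chi N/2$. Every point has a neighborhood meeting at most $K_N$ of the sets $Z_w$ with $w$ of length $N$. By compactness there is $\rho>0$ such that the same holds for every subset of $D$ of diameter less than $\rho$. Fix $A>0$ with $(\#\A)^Ne^{-A/2}\leq1$.

For $x\in\gamma$ in the domain of $T^{(j+1)N}$, the loss due to cutting in the $j$-th block of $N$ iterates is
\[
I_j(x)=\log\frac{|J_{jN}(x)|}{|J_{(j+1)N}(x)|}\geq0 .
\]
Call the block \emph{long} if $|\gamma_{jN}(x)|\geq\rho$ and $I_j(x)\leq A$. Put $I_j'=I_j$ for long blocks and $I_j'=0$ for the others, and let $I_j''=I_j-I_j'$.

We first show that the losses $I''_j$ are small on average. Fix an interval $J_{jN}$, and let $p_i$ be the relative lengths of the intervals $J_{(j+1)N}$ inside it. Consider the mean of $e^{I_j''/2}$ over $J_{jN}$, counting zero where it is undefined. If $|\gamma_{jN}|<\rho$, there are at most $K_N$ subintervals, and the mean is $\sum_ip_i^{1/2}\leq K_N$. Otherwise the mean is at most
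\[
1+\sum_{p_i<e^{-A}}p_i^{1/2}\leq1+(\#\A)^Ne^{-A/2}\leq2 .
\]
By induction, the integral of $\exp(\frac12\sum_{j<m}I_j'')$ with respect to $m_\gamma$, over the domain of $T^{mN}$, is at most $(2K_N)^m$. By Markov's inequality, the set where $\sum_{j<m}I_j''>2m\log(4K_N)$ has measure at most $2^{-m}$. The Borel--Cantelli lemma gives, for almost every $x\in\gamma\cap X^+$ and all large $m$,
\begin{equation}\label{e_short}
\sum_{j<m}I_j''\leq\chi Nm/2 .
\end{equation}

The total loss, in contrast, is large. Take $|v|=1$. Since $|J_{mN}(x)|\,|DT^{mN}(x)v|\leq R$, we have
\[
\sum_{j<m}I_j=\log\frac{|\gamma|}{|J_{mN}(x)|}\geq\log|DT^{mN}(x)v|+\log\frac{|\gamma|}R .
\]
The upper limit defining $\lambda(x,v)$ can be taken along multiples of $N$. So if $\lambda(x,v)>\chi$, the sum above exceeds $\chi Nm$ for infinitely many $m$. Put $b=\chi N/4$. By \eqref{e_short}, we get $\sum_{j<m}I_j'\geq2bm$ for infinitely many $m$.

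For such an $m$ we use Pliss's argument \cite{Pl}. Let $S_l=\sum_{j<l}(I_j'-b)$, and call $l\geq1$ a record if $S_l\geq S_i$ for all $0\leq i<l$. The running maximum of $S_l$ increases only at records, each time by at most $A$, and $S_m\geq bm$. Hence there are at least $bm/A$ records $l\leq m$.

Let $l$ be a record. Then $I'_{l-1}\geq b>0$, so block $l-1$ is long, and therefore
\[
|\gamma_{lN}(x)|\geq\rho e^{-A}\Lambda^{-N}.
\]
Moreover, for $0\leq i\leq l$,
\[
|T^{iN}J_{lN}(x)|=|\gamma_{iN}(x)|\exp\Big(-\sum_{j=i}^{l-1}I_j\Big)\leq Re^{-b(l-i)} .
\]
Intermediate iterates cost at most a factor $\Lambda^N$. Thus $lN$ is a good time for $\delta=\rho e^{-A}\Lambda^{-N}$, $C=R\Lambda^N$ and $c=\chi/4$. These times have upper density at least $\beta=\chi/(4A)$. None of the constants depends on $\gamma$.
\end{proof}

The upper density may be attained at different times for different points. We therefore cannot simply average the images of $m_\gamma$, and we work along a single typical orbit.

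\begin{proof}[Proof of Lemma~\ref{l_limit}]
Extend itineraries to negative times by a fixed letter. Let $p_n(x)\in\A^-$ be the past of $x$ as seen from time $n$; it is constant on $J_n(x)$. Given a continuous function $f$ on $\A^-\times D$, put
\[
F_n(x)=f(p_n(x),T^nx)-\int f(p_n(x),\cdot)\dd m_{\gamma_n(x)}
\]
if $n$ is a good time for $x$, and $F_n(x)=0$ at all other points of $\gamma$. The $F_n$ are uniformly bounded. Since $T^n$ is affine on each interval $J_n$, the function $F_n$ has mean zero on it.

Suppose that $f$ is uniformly Lipschitz in its second variable, and let $k<n$. On an interval $J_n$ for which $n$ is good, $F_k$ varies by at most $\operatorname{Lip}(f)\,Ce^{-c(n-k)}$. Therefore
\[
\int F_kF_n\dd m_\gamma=O(e^{-c(n-k)})\qquad\text{and}\qquad\int\Big(\sum_{k<n}F_k\Big)^2\dd m_\gamma=O(n).
\]
Chebyshev's inequality and the Borel--Cantelli lemma along the squares, together with boundedness, give
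\begin{equation}\label{e_lln}
\frac1n\sum_{k<n}F_k(x)\to0
\end{equation}
almost everywhere. Using a countable dense set of functions, we obtain \eqref{e_lln} for almost every $x$ and all continuous $f$ at once.

Fix such an $x\in X^+$ whose good times have upper density at least $\beta$. Let $y\in(\A\times D)^\Z$ list its itinerary and its orbit, with arbitrary points of $D$ at negative times. Choose $n_i\to\infty$ realizing the upper density, such that the weak limits
\[
\mu=\lim_i\frac1{n_i}\sum_{k<n_i}\delta_{\sigma^ky},\qquad
\kappa=\lim_i\frac1{n_i}\sum_{k<n_i,\ k\text{ good}}\delta_{(p_k(x),\overline{\gamma_k(x)})}
\]
exist. Each of the closed conditions defining $\Omega$ and $\Gamma$ holds for all but finitely many terms of the corresponding sum. So $\mu$ is an invariant probability measure on $\Omega$, and $\kappa$ is a measure on $\Gamma$ of mass at least $\beta$.

For continuous $f\geq0$, \eqref{e_lln} shows that the left side of \eqref{e_marked} equals
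\[
\lim_i\frac1{n_i}\sum_{k<n_i,\ k\text{ good}}f(p_k(x),T^kx),
\]
which is at most the right side. Properties (i) and (ii) hold by construction.
\end{proof}

Next we show that a marked measure has stable segments. The reason is that, if they degenerated, the future would leave only $2K_n$ choices for the last $n$ symbols of the past, and the entropy would vanish.

\begin{proof}[Proof of Lemma~\ref{l_stable}]
We repeatedly use the following consequence of \eqref{e_marked}.
\begin{itemize}
\item[($*$)] If $\mu(\Omega_0)=1$, then for $\kappa$-almost every $(a^-,W)$ and $m_W$-almost every $x$, there is $y\in\Omega_0$ with past $a^-$ and $x_0=x$.
\end{itemize}
To see this, replace $\Omega_0$ by a $\sigma$-compact subset of full measure. Then apply \eqref{e_marked} to the complement of its image under $y\mapsto(a^-,x_0)$.

\smallskip\emph{Step 1: we may assume that $\mu$ is ergodic.}
The ergodic component of $\mu$-almost every $y$ is $e(y)=\lim\frac1n\sum_{k=1}^n\delta_{\sigma^{-k}y}$. This limit depends only on $(a^-,x_0)$. For $(a^-,W)\in\Gamma$ it does not depend on $x_0\in W$, because backward orbits of points of $W$ are asymptotic. By ($*$), $e$ is therefore also defined $\kappa$-almost everywhere on $\Gamma$.

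Let $P=e_*\mu$. Then $e_*\kappa\leq P$, and we can write $\kappa=\int\kappa_{\mu'}\dd P(\mu')$ with $\kappa_{\mu'}$ carried by $\{e=\mu'\}$. Apply \eqref{e_marked} to $f\cdot(g\circ e)$, where $g\geq0$ is any Borel function and $f$ ranges over a countable dense set of non-negative continuous functions. It follows that $(\mu',\kappa_{\mu'})$ satisfies \eqref{e_marked} for $P$-almost every $\mu'$. Choose an ergodic $\mu'$ among these with $\kappa_{\mu'}\neq0$ and $\operatorname{supp}\kappa_{\mu'}\subset\operatorname{supp}\kappa$, and replace $(\mu,\kappa)$ by this pair.

\smallskip\emph{Step 2: the entropy is positive.}
Let $\lambda^-\leq\lambda^+$ be the exponents of the cocycle $DT_{a_0}$ over $(\Omega,\sigma,\mu)$. Let $(a^-,W)\in\Gamma$, and let $y$ be an Oseledets regular point with past $a^-$. The direction of $W$ is exponentially contracted in the past. It thus lies in the sum of the Oseledets spaces with positive exponents, and it is exponentially expanded in the future. In particular $\lambda^+>0$, by ($*$). Define
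\[
V(y)=\bigcap_{n\geq1}\overline{Z_{a_0\cdots a_{n-1}}}.
\]
This compact convex set depends only on $a^+$ and contains $x_0$, and $T_{a_0}V(y)\subset V(\sigma y)$. Its forward images are bounded. Hence, for regular $y$, it is either a point or a segment whose direction has exponent $\lambda^-\leq0$. In the second case it is not parallel to $W$.

Let $h$ be the entropy of the process $(a_n)$. If $h=0$, then $a^+$ is almost surely a function of $a^-$. By ($*$), almost all points of a typical $W$ would then lie in one and the same set $V(y)$, which we have just excluded. So $h>0$.

\smallskip\emph{Step 3: the stable segments do not degenerate.}
We claim that the following statement is false, where a single point counts as its own endpoint:
\begin{equation}\label{e_false}
\text{for almost every $y$, some endpoint of $V(y)$ lies in $\overline{Y_{a_{-n}\cdots a_{-1}}}$ for all $n$.}
\end{equation}
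If it were true, then given $a^+$ the word $a_{-n}\cdots a_{-1}$ could take at most $2K_n$ values. We would get
\[
nh=H(a_{-n}\cdots a_{-1}\mid a^+)\leq\log(2K_n),
\]
contradicting Lemma~\ref{l_complexity}.

Consider the set of $y$ for which $V(y)$ is a non-degenerate segment with $x_0$ in its relative interior. It is forward invariant, so it has measure $0$ or $1$. Since $x_0\in\overline{Y_{a_{-n}\cdots a_{-1}}}$ always holds, measure $0$ would imply \eqref{e_false}. Thus this set has full measure, and $\lambda^-\leq0$.

Now put
\[
g(y)=\log\frac{|V(\sigma y)|}{|T_{a_0}V(y)|}\geq0 .
\]
Then
\[
\sum_{k<n}g(\sigma^ky)=\log|V(\sigma^ny)|-\log|V(y)|-n\lambda^-+o(n).
\]
By recurrence, $\log|V(\sigma^ny)|$ is bounded along a subsequence, so Birkhoff's theorem gives $\int g\dd\mu=-\lambda^-$. If $\lambda^-=0$, then $g=0$ almost everywhere. For $w=a_{-n}\cdots a_{-1}$ this gives $V(y)=T_wV(\sigma^{-n}y)\subset\overline{Y_w}$, which is again \eqref{e_false}. Hence $\lambda^-<0$.

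\smallskip\emph{Step 4: typical orbits avoid the singularities.}
A segment contained in $\overline{X_a}$ either has its relative interior in $X_a$ or lies in an edge of $X_a$. Apply this to the forward images of $V(y)$. There are two possibilities: either all relative interior points of $V(y)$ belong to $X^+$ and have itinerary $a^+$, or $V(y)$ lies in one of the countably many lines $T_w^{-1}\ell$, where $\ell$ contains an edge. Those of these lines which are not parallel to $W$ meet $W$ in a countable set.

By ($*$) and Step 3, for typical $W$ and almost every $x\in W$ we therefore have an open segment $V_x\ni x$, namely the relative interior of $V(y)$. It is not parallel to $W$, it is contained in $X^+$, and all its points have the itinerary of $x$. The segments $V_x$ are pairwise disjoint. Indeed, two of them which meet have the same itinerary, so they coincide, and they cross $W$ only once.

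By \eqref{e_marked}, it follows that $\mu(x_0\in X^+)>0$. If $x_0\in X^+$, its itinerary must be $a^+$, because the $X_a$ are open and disjoint. So this event is forward invariant, and it has full measure. By invariance, $x_n\in X_{a_n}$ for all $n\in\Z$ almost surely. Since $T$ is injective, $y\mapsto x_0$ is an isomorphism from $\mu$ to an ergodic $T$-invariant measure $\nu$ on $X$, with exponents $\lambda^-<0<\lambda^+$.

\smallskip\emph{Step 5: $\nu$ is an SRB measure.}
Let $\nu^{\rm ac}\leq\nu$ be the measure obtained by keeping only the absolutely continuous part of each conditional measure of $\nu$ on the sets $U(x)$. The left side of \eqref{e_marked} defines a non-zero measure dominated by $\nu$. Its conditional measures are averages of measures $m_W$ with $W\subset\overline{U(x)}$. Hence $\nu^{\rm ac}\neq0$.

The map $T$ sends $U(x)\cap X_{a_0}$ affinely onto $U(Tx)$. So $T_*\nu^{\rm ac}$ is dominated by $\nu$ and has absolutely continuous conditional measures, which means that $T_*\nu^{\rm ac}\leq\nu^{\rm ac}$. The two measures have the same mass, so $\nu^{\rm ac}$ is invariant. By ergodicity it is a multiple of $\nu$, and $\nu$ is an SRB measure.

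\smallskip\emph{Step 6: nearby segments meet the basin.}
Fix a typical $(a^-,W)\in\operatorname{supp}\kappa$. Almost every $x\in W$ lies in $B(\nu)$, and $V_x$ is exponentially contracted by the iterates of $T$. Hence $V_x\subset B(\nu)$.

Take orthonormal coordinates $(s,t)$ in which $W$ lies on the axis $t=0$. There are $r>0$ and a compact set $E$ of positive length, made of such points and contained in the relative interior of $W$, with
\[
V_s\supset\{(s+\theta(s)t,\,t):|t|\leq r\},\qquad|\theta(s)|\leq1/r\qquad\text{for }s\in E .
\]
Since these segments are disjoint, $|\theta(s)-\theta(s')|\leq|s-s'|/r$ on $E$.

A segment $W'$ close to $W$ lies on a line $t=\alpha+\alpha's$ with $\alpha,\alpha'$ small. This line meets the line of $V_s$ at the point $(s+\theta(s)t(s),\,t(s))$, where
\[
t(s)=\frac{\alpha+\alpha's}{1-\alpha'\theta(s)} .
\]
As $W'\to W$, the supremum norms and the Lipschitz constants on $E$ of $t(\cdot)$ and of $\theta(\cdot)t(\cdot)$ tend to zero. For $W'$ close enough to $W$, the intersection points thus lie on $W'$ and on $V_s$, and they form a set of length at least $|E|/2$. So there is $\eta>0$ such that
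\begin{equation}\label{e_hol}
\Big|W'\cap\bigcup_{s\in E}V_s\Big|\geq\eta
\end{equation}
for every $W'$ at distance less than $\eta$ from $W$. In particular $|W'\cap B(\nu)|\geq\eta$.

\smallskip\emph{Step 7: mixing.}
The partition $\{X_a\}$ is generating for $\nu$, because $U(x)$ and $V(y)$ meet in a single point. By the Rokhlin--Sinai theorem, the Pinsker algebra is measurable both with respect to $a^-$ and with respect to $a^+$. Let $\varphi$ be a real function generating it, and write $\varphi=\varphi^-(a^-)=\varphi^+(a^+)$ almost everywhere.

By ($*$), for $\kappa$-almost every $(b^-,W')$, almost every point of $W'$ has an itinerary at which $\varphi^+$ equals $\varphi^-(b^-)$. We may choose $(a^-,W)$ and $E$ in Step 6 so that this holds at all points of $E$. Since the itinerary is constant on each $V_s$, \eqref{e_hol} gives $\varphi^-(b^-)=\varphi^-(a^-)$ for almost every $(b^-,W')$ with $W'$ near $W$. Such pairs have positive $\kappa$-measure, so by \eqref{e_marked} the Pinsker algebra has an atom. By ergodicity it consists of a finite number $p$ of cyclically permuted atoms. On each of them $T^p$ has trivial Pinsker algebra, which is the K-property.
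\end{proof}

It remains to count sectors. We do so in the analytic setting, using the following standard facts (see \cite{BM}). Let $S\subset\R^2$ be a compact semianalytic set of dimension at most one. Near any point $z$, the set $S\setminus\{z\}$ is a finite union of disjoint arcs ending at $z$, called \emph{half-branches}. At all but finitely many points of $S$ there are exactly two of them. The germ at $z$ of an open semianalytic set, with $z$ removed, has finitely many connected components, called \emph{sectors}. Each half-branch is, as a germ, either contained in a given sector or disjoint from it. Under (A1), half-branches are rays and sectors are angles.

\begin{proof}[Proof of Lemma~\ref{l_complexity}]
The inverse of $T$ satisfies the same assumptions, and the sets $Y_w$ are its smoothness domains. It is therefore enough to bound the number of words $w$ of length $n$ with $z\in\overline{Z_w}$, uniformly in $z$.

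Let $S=\bigcup_a\partial X_a$, which is disjoint from $X$. Let $M\geq2$ be strictly larger than the number of half-branches of $S$ at any point. Fix $z$. A \emph{node of level $n$} is a pair $(w,Q)$, where $w$ has length $n$, $z\in\overline{Z_w}$, and $Q$ is a sector of $Y_w$ at the \emph{apex} $T_wz$. Each word to be counted occurs in at least one node.

The nodes form a tree, whose root is the punctured germ of the plane at $z$. The children of $(w,Q)$ are the pairs $(wa,T_aQ')$, where $Q'$ is a component of $Q\setminus S$ contained in $X_a$. Call a node \emph{active} if $Q$ contains a half-branch of $S$. An active node has at most $M$ children, and any other node has at most one.

Fix an integer $L\geq1$. Call an active node \emph{quick} if it has an active ancestor at most $L$ levels above it. We claim that the number of quick nodes in each level is bounded by a constant depending only on $T$ and $L$.

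For each word $u$ of length between $1$ and $L$, choose a finite union $N_u$ of closed squares which is a neighborhood of $\overline{Z_u}$ and lies in the domain of $T_u$. Put $S_u=T_u(S\cap N_u)$. Let $F_L$ be the set of points of the sets $S_u$ at which $S_u$ or $S\cup S_u$ does not have exactly two half-branches. This set is finite.

Let $(w,Q)$ be quick, and write $w=w_0u$, where $w_0$ is the word of an active ancestor and $u$ has length between $1$ and $L$. The apex of that ancestor lies in $S\cap\overline{Z_u}$, so $T_wz\in S_u$. Moreover $Q\subset Y_u$, and $Y_u$ is disjoint from $S_u$ because $Z_u$ is disjoint from $S$. But $Q$ contains a half-branch of $S$. So $S\cup S_u$ has more half-branches at $T_wz$ than $S_u$ has, and hence $T_wz\in F_L$.

This is where injectivity enters. By (A0), distinct nodes of the same level with the same apex have disjoint sectors. A given half-branch of $S$ at a point of $F_L$ thus lies in the sector of at most one node of each level. Each level therefore has at most $M\,\#F_L$ quick nodes, which proves the claim.

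Now take a node of level $n$. Follow its ancestry back until reaching a child of a quick node or, if there is none, the root. There are at most $1+nM^2\,\#F_L$ possible starting nodes. On the path from the starting node to level $n-1$ no node is quick, so the active nodes are more than $L$ levels apart. Such a path branches at most $n/L+1$ times, each time in at most $M$ ways. The number of nodes of level $n$ is consequently at most
\[
\big(1+nM^2\,\#F_L\big)\,M^{n/L+1},
\]
for every $z$. Its exponential growth rate is at most $(\log M)/L$. Since $L$ is arbitrary, the lemma follows.
\end{proof}

\end{document}
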